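\documentclass[11pt,reqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\SU}{\mathrm{SU}}
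\newcommand{\Uone}{\mathrm{U}(1)}
\newcommand{\I}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{The Higgs mechanism as a scaling limit, for every gauge group,\\ representation and potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We identify the weak coupling scaling limit of lattice Yang--Mills--Higgs theory for every compact gauge group, every representation, every invariant confining polynomial potential, and every dimension $d\ge2$. The infinite volume limit is taken first. Then the lattice spacing $\ve$ and the gauge coupling $g$ tend to zero with $g\le \ve^{1+\delta}$, where $\delta>0$ is arbitrary. The limit consists of a massive Proca field for each broken generator, a massless Maxwell field for each unbroken generator, and scalar Higgs fields, all with the classically predicted masses. In particular, the bosonic part of the lattice Standard Model converges to the $W$, $Z$, photon, gluon and Higgs fields, with $m_W=m_Z\cos\theta_W$. We also show that the exponent $1$ cannot be lowered. Earlier scaling limits of this kind needed complete symmetry breaking, a Higgs field of fixed length, and $g=O(\ve^{50d})$ or smaller. The limits obtained here are Gaussian.
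\end{abstract}

\tableofcontents

\section{Lattice Yang--Mills theory with a general Higgs sector}

The Higgs mechanism \cite{EB,Higgs,Kibble} describes a gauge field coupled to a scalar field that sits near a minimum $v$ of an invariant potential. The gauge bosons that move $v$ become massive, those that fix $v$ stay massless, and the remaining scalar modes survive as Higgs bosons. All three kinds of particle occur in the Standard Model \cite{Weinberg}. Chatterjee \cite{Ch} derived the mechanism as a scaling limit in two models where only the first kind occurs. He pointed to two obstacles to going further: gauge groups such as $\SU(3)$, for which part of the gauge symmetry survives, and Higgs potentials that do not freeze the length of the field. This paper removes both.

\subsection{Definition}\label{defsec}
Fix $d\ge 2$ and the following data.
\begin{itemize}
\item A compact Lie group $G$, realized as a group of orthogonal matrices, with Lie algebra $\fg$. We write $|U-U'|$ for the Frobenius distance.
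\item A smooth conjugation invariant \emph{plaquette action} $s:G\to[0,\infty)$ with $s(U^{-1})=s(U)$, which vanishes only at $I$ and has a positive definite Hessian there. The Hessian is our inner product on $\fg$, so that $s(e^\xi)=\frac12|\xi|^2+O(|\xi|^4)$. The Wilson action is an example.
\item An orthogonal representation of $G$ on $\R^K$, $K\ge0$, written $\phi\mapsto U\phi$.
\item A $G$-invariant polynomial $V$ on $\R^K$ with minimum value $0$, whose homogeneous part of top degree is positive away from the origin. The compact set $\cV:=\{V=0\}$ is the set of \emph{vacua}.
\end{itemize}
No nondegeneracy is assumed of $V$. There are constants $C$ and $q\ge2$ such that for all $y$, and all $z$ with $\dist(z,\cV)\le1$,
\begin{gather}
|y|^2\le C(1+V(y)),\qquad \min\{1,\dist(y,\cV)\}^q\le CV(y),\label{V1}\\
\langle\nabla V(y)-\nabla V(z),y-z\rangle\ge -C|y-z|^2.\label{V2}
\end{gather}
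The second bound is the {\L}ojasiewicz inequality \cite{BM}, and the others follow from the positivity of the top degree part. Our proof works for any smooth invariant $V\ge 0$ with a polynomially bounded gradient and a nonempty zero set that satisfies \eqref{V1} and \eqref{V2}.

Let $\Lambda:=(\Z/2L\Z)^d$. A configuration assigns $U_{xy}=U_{yx}^{-1}\in G$ to each edge and $\phi_x\in\R^K$ to each vertex. The holonomy of a path is the ordered product of the $U_{xy}$ along it, and $U_p$ is the holonomy around a plaquette $p$. Given a gauge coupling $g$ and a lattice spacing $\ve$, let $\alpha:=\ve/g$ and
\[
S(U,\phi):=\frac1{g^2}\sum_p s(U_p)+\frac{\alpha^2}{2}\sum_{xy}|U_{xy}\phi_y-\phi_x|^2+\alpha^2\ve^2\sum_xV(\phi_x).
\]
The theory is the probability measure with density proportional to $e^{-S}$ with respect to Haar and Lebesgue measure. The relation $\alpha g=\ve$ is the one used in \cite{Ch}, and the factor in front of $V$ puts the scalar masses on the same scale as the vector masses. In terms of $\varphi:=\ve\phi$ and $(\nabla^U\varphi)_{xy}:=U_{xy}\varphi_y-\varphi_x$, we have $S=\cS/g^2$, where
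\begin{equation}\label{energy}
\cS:=\sum_ps(U_p)+\frac12\|\nabla^U\varphi\|_2^2+\ve^4\sum_xV(\varphi_x/\ve).
\end{equation}
An \emph{infinite volume state} is any weak limit point $\mu$ of these measures as $L\to\infty$ with $g$ and $\ve$ fixed. Such limit points exist; see the remark after Lemma \ref{varlmm}.

\subsection{Gauge transforms and observables}\label{obssec}
A gauge transform $\gamma=(\gamma_x)$ sends $U_{xy}$ to $\gamma_xU_{xy}\gamma_y^{-1}$ and $\phi_x$ to $\gamma_x\phi_x$. It preserves $\mu$. Let $\pi(U)$ be the Frobenius projection of $\frac12(U-U^{-1})$ on $\fg$. The \emph{field strengths} are
\begin{align*}
F_{ij}(x)&:=\frac14\sum_{a,b=\pm1}ab\,\pi\big(\hol(x,\,x+ae_i,\,x+ae_i+be_j,\,x+be_j,\,x)\big)\in\fg,\\
D_i(x)&:=\frac12\big(U_{x,x+e_i}\varphi_{x+e_i}-U_{x,x-e_i}\varphi_{x-e_i}\big)\in\R^K .
\end{align*}
The letter $O$ will stand for any one of them. A gauge transform acts on $O(x)$ through $\gamma_x$ alone, and $O$ changes sign under the reflection of the $i$th axis. We use two kinds of observables built from $O$.

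\emph{Gauge invariant local fields.} If $h$ is a smooth $G$-equivariant map from $\R^K$ to the space in which $O$ takes values, then $\langle h(\phi_x),O(x)\rangle$ is gauge invariant.

\emph{Smoothed fields.} Fields that are charged under the unbroken symmetry cannot be reached in this way. For them we use the gradient flow, as in \cite{Luscher,CG,CC}. In a lattice cube, call the interior vertices and the edges that meet them \emph{active}, and all the others \emph{frozen}. Let $R:=\lceil\ve^{-1}\log^2(1/g)\rceil$. For $t>0$, run the gradient flow of $\cS$ in the active variables $(U,\varphi)$ of the cube of radius $R$ around $x$, for time $t\ve^{-2}$. Let $O^t(x)$ be the resulting value of $O(x)$. It is a local function of the configuration, and it has the same gauge and reflection covariance as $O(x)$. To compare values at different points, we transport them with the holonomy $W_{y,x}$ along a shortest lattice path from $y$ to $x$.

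\subsection{Example: the Standard Model}\label{smsec}
Let $G=\SU(3)\times\SU(2)\times\Uone$ act on $\C^2$ by $(u_3,u_2,u_1)\phi=u_1u_2\phi$. Fix positive $g_1,g_2,g_3,\lambda$, and let
\[
s=\frac{2}{g_3^2}\Re\tr(I-u_3)+\frac{2}{g_2^2}\Re\tr(I-u_2)+\frac4{g_1^2}\Re(1-u_1),\qquad V(\phi)=\frac\lambda4(|\phi|^2-1)^2 .
\]
This is the lattice Standard Model without its fermions. The vacua form one orbit, whose stabilizer has Lie algebra $\mathfrak{su}(3)\oplus\mathfrak u(1)$.

\subsection{Example: $\SU(3)$ theory}
Let $G=\SU(3)$, $s(U)=\Re\tr(I-U)$ and $V(\phi)=(|\phi|^2-1)^2$. In the fundamental representation, the vacua form one orbit with stabilizer $\SU(2)$. In the adjoint representation, they form a one-parameter family of orbits with stabilizers $\Uone^2$ or $\mathrm U(2)$. These are the two representations singled out in \cite{Ch} as beyond the reach of unitary gauge fixing.

\section{The limiting Gaussian fields}
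Fix $v\in\cV$. Define $\sT:\fg\to\R^K$ by $\sT\xi:=\xi v$. The \emph{mass matrix} $\sM\ge0$ acts as
\[
\sM:=\sT^*\sT\ \text{ on }\fg,\qquad \sM:=\sT\sT^*+\nabla^2V(v)\ \text{ on }\R^K .
\]
Let $\mathsf A_1,\dots,\mathsf A_d$ (with values in $\fg$) and $\mathsf H$ (with values in $\R^K$) be independent centered Gaussian fields on $\R^d$ with covariance $(-\Delta+\sM)^{-1}$. Put
\[
\mathsf F_{ij}:=\partial_i\mathsf A_j-\partial_j\mathsf A_i,\qquad \mathsf D_i:=\partial_i\mathsf H+\sT\mathsf A_i .
\]
These fields have bounded spectral densities. So they are well-defined random distributions even for $d=2$, where the massless components of $\mathsf A$ and $\mathsf H$ exist only modulo constants. Let $\mathsf F^t_{ij}$ and $\mathsf D^t_i$ be the smooth fields obtained by first applying $e^{t(\Delta-\sM)}$ to $\mathsf A$ and $\mathsf H$. We write $\mathsf O$ for the field that corresponds to $O$.

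The particle content is read off as follows. Let $(\xi_k)$ be an orthonormal basis of $\fg$ that diagonalizes $\sT^*\sT$, and let $m_k:=|\xi_kv|$. Invariance of $V$ gives $\nabla^2V(v)\sT=0$. Let $(n_l)$ be an orthonormal basis of $(\sT\fg)^\perp$ that diagonalizes $\nabla^2V(v)$, with eigenvalues $\mu_l^2$.

\begin{lmm}\label{contentlmm}
We have $\mathsf F=\sum_k(d\mathsf P_k)\,\xi_k$ and $\mathsf D=\sum_k\mathsf P_k\,\xi_kv+\sum_l(d\mathsf H_l)\,n_l$, where the $\mathsf P_k$ and $\mathsf H_l$ are independent. If $m_k>0$, then $\mathsf P_k$ is the Euclidean Proca field of mass $m_k$, that is, the Gaussian $1$-form with covariance $(d^*d+m_k^2)^{-1}$. If $m_k=0$, then $d\mathsf P_k$ is the free Maxwell field. Each $\mathsf H_l$ is a free scalar field of mass $\mu_l$.
\end{lmm}
\begin{proof}
Let $\mathsf H_l:=\langle\mathsf H,n_l\rangle$, and let $\mathsf P_k:=\langle\mathsf A,\xi_k\rangle$ if $m_k=0$. For $m_k>0$, the vectors $\xi_kv/m_k$ form an orthonormal basis of $\sT\fg$ on which $\sM$ has eigenvalues $m_k^2$. So $\mathsf P_k:=\langle\mathsf A,\xi_k\rangle+m_k^{-2}d\langle\mathsf H,\xi_kv\rangle$ has covariance $(-\Delta+m_k^2)^{-1}(1+m_k^{-2}dd^*)=(d^*d+m_k^2)^{-1}$. The two formulas follow by substitution.
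\end{proof}

\section{Main results}
\subsection{The scaling limit}
Let $\sigma:=g\ve^{d/2}$.

\begin{thm}\label{mainthm}
Fix $\delta\in(0,1]$ and the data of Subsection \ref{defsec}. Let $\ve\to0$ with $g\le\ve^{1+\delta}$, and for each $(\ve,g)$ take any infinite volume state. Then the laws of $\phi_0$ are tight, and every limit point is a $G$-invariant law on $\cV$. Along any sequence on which $\phi_0$ converges in law to a random vacuum $v$, the following convergences in law hold.
\begin{enumerate}
\item[\rm(a)] For $t>0$, $z\in\R^d$ and $x=\lfloor z/\ve\rfloor$,
\[
\sigma^{-1}W_{0,x}O^t(x)\to\mathsf O^t(z).
\]
\item[\rm(b)] For $f\in C_c^\infty(\R^d)$ and smooth equivariant $h$,
\[
\sigma^{-1}\sum_{x\in\Z^d}\ve^df(\ve x)\,\langle h(\phi_x),O(x)\rangle\to\langle h(v),\mathsf O(f)\rangle .
\]
\end{enumerate}
They hold jointly with $\phi_0\to v$, and jointly for any finite number of choices of $O,t,z,f,h$. Conditionally on $v$, the fields on the right are the Gaussian fields of Section 2.
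\end{thm}

If $\cV$ is a single orbit, then $v$ is uniform on it and no subsequence is needed. Part (a) covers all components of the limit. Part (b) involves no smoothing, no parallel transport and no choice of gauge. It is a rigorous form, at leading order, of the principle of Fr\"ohlich, Morchio and Strocchi \cite{FMS} that gauge invariant composite fields reproduce the elementary fields.

\begin{cor}
The scaling limit of the model of Subsection \ref{smsec} consists of the following independent fields: nine Maxwell fields (eight gluons and the photon), two Proca fields of mass $m_W=g_2/2$, one Proca field of mass $m_Z=\frac12\sqrt{g_1^2+g_2^2}$, and one scalar field of mass $\sqrt{2\lambda}$. In particular, $m_W=m_Z\cos\theta_W$, where $\tan\theta_W=g_1/g_2$.
\end{cor}
\begin{proof}
An orthonormal basis of $\mathfrak{su}(2)\oplus\mathfrak u(1)$ is given by $\I g_2/2$ times the Pauli matrices, together with $\I g_1/2$. Compute $|\xi v|^2$ and $\nabla^2V(v)$ at a unit vector $v$, and apply Theorem \ref{mainthm} and Lemma \ref{contentlmm}.
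\end{proof}

In this model, part (b) gives the gradient of the Higgs field for $h(\phi)=\phi$, the $Z$ field for $h(\phi)=\I\phi$, and the photon for $h(\phi)=(0,\I(2\phi\phi^*-|\phi|^2I),-\I|\phi|^2)\in\fg$. For $\SU(3)$ theory in the fundamental representation, the limit has three Maxwell fields, four Proca fields with $m^2=1/2$, one Proca field with $m^2=2/3$, and one massive scalar.

\subsection{Sharpness of the exponent}
The theorem becomes false if $1+\delta$ is replaced by any exponent below $1$.
\begin{prop}\label{sharpprop}
Let $G=\Uone$ act on $\C$, and let $V(\phi)=\frac14(|\phi|^2-1)^2$, $h(\phi)=\I\phi$ and $O=D_1$. Let $f\ge0$ be a nonzero test function. If $g\to0$ and $g/\ve\to\infty$, then the left side of {\rm(b)} tends to infinity in absolute value, in probability.
\end{prop}
Heuristically, the same threshold is seen in the masses. The one-loop correction to the squared Higgs mass has order $g^2$ in lattice units, and the classical value has order $\ve^2$.

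\subsection{Comparison with prior work}
Chatterjee \cite{Ch} obtained the Proca limit for $\Uone$ and $\SU(2)$ with a fundamental Higgs field of fixed length, assuming $g=O(\ve^{50d})$. Rajasekaran, Yakir and Zhou \cite{RYZ} extended this to any compact connected $G$ with a $G$-valued Higgs field, with $g$ at most a large power of $\ve$. In both papers the symmetry is completely broken. The Higgs field can then be gauged away, what remains is a gauge field with an explicit mass term, and the limit has neither massless fields nor scalars. Both proofs approximate the model in total variation on a box of physical size, which is the source of the large exponents. Theorem \ref{mainthm} does not contain these results, because it does not cover fields of fixed length. To our knowledge, it is the first scaling limit in $d\ge3$ that exhibits partial breaking of a non-Abelian gauge symmetry.

At fixed lattice spacing, mass generation was proved in various regimes by Osterwalder and Seiler \cite{OS}, by Balaban, Imbrie, Jaffe and Brydges \cite{BIJB}, and by Chatterjee and Yakir \cite{CY}. Maxwell limits of pure $\Uone$ theory go back to Gross \cite{Gross} and Driver \cite{Driver}; see \cite{CQS} for a dynamical version. Interacting continuum limits are a different problem. Among the main results there are King's construction of the Abelian Higgs model \cite{King}, Balaban's ultraviolet stability theorems \cite{Bal85,Bal89}, the local solution theory for the three-dimensional Langevin dynamics \cite{CCHS}, and the construction of the two-dimensional non-Abelian Yang--Mills--Higgs measure by Bringmann, Cao, Hairer and Zhao \cite{BCHZ}. In $d=2$ the interacting theory corresponds to $g\asymp\ve$, the edge of our range.

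Several of our tools adapt known ideas. Lemma \ref{azuma} is a version, for reflection positive processes, of the forward-backward martingale bounds of Lyons and Zheng \cite{LZ} and of Naor, Peres, Schramm and Sheffield \cite{NPSS}. Its application gives a tail version of Seiler's area bound \cite{Seiler}. The dyadic choice of gauge resembles that of Chevyrev \cite{Chev}. Lemma \ref{varlmm} is in the spirit of the variational method of Barashkov and Gubinelli \cite{BG}. Fixing the gauge by a drift in the Langevin equation is due to Zwanziger \cite{Zw}, and is the DeTurck trick of \cite{CCHS}.

\subsection{Sketch of the proof}
When some symmetry is unbroken, no mass term keeps the field near the identity or damps the effect of distant boundary conditions. Reflection positivity takes over both of these jobs.

First, we prove a concentration inequality for reflection positive processes. It shows that a rectangle of area $a$ has holonomy within about $g\sqrt a$ of the identity. This yields a gauge in which the connection is nearly as small as $g$ on a box larger than $1/\ve$. A variational argument then puts $\phi$ uniformly close to a vacuum. Nothing is linearized so far, and the errors are much larger than the signal $\sigma$.

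Second, we run the Langevin dynamics in the box for a time slightly longer than $\ve^{-2}$. This preserves $\mu$. With a gauge fixing drift, the equation is a massive heat equation plus nonlinear terms. Each quadratic term carries a derivative or a factor $\ve$, and a Dyson expansion on polynomials converges in powers of $\|X\|_\infty/\ve$, where $X$ is the deviation from the vacuum. Every observable becomes its Gaussian part, plus a small martingale, plus a \emph{background} that depends only on the initial data and is very smooth.

Third, the background could a priori be much larger than $\sigma$. But the field strengths are odd under reflection, so reflection positivity makes their values at mirror image points negatively correlated. A large smooth background would correlate them positively. Hence the background is negligible.

\subsection{Open questions}
We do not construct a non-Gaussian limit, and we prove no decay of correlations at fixed $\ve$. The natural next problem is to let $g$ decay more slowly than $\ve$ while tuning the coefficients of $V$. In $d=4$ one expects the limit in part (a) to persist as long as $g^2\log(1/\ve)\to0$. It would also be interesting to determine the law of $v$ when $\cV$ contains several orbits.

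\section{A priori estimates}
\subsection{Conventions}
Except in Subsection \ref{sharpsec}, we assume that $g\le\ve^{1+\delta}$ and that $\ve$ is small. Let
\[
\beta:=\delta/4,\qquad \nu:=\beta/8q,\qquad n_0:=\lceil(d+10)/\nu\rceil,\qquad r:=\ve g^\nu .
\]
Note that $g\le\ve g^{2\beta}$. After these, we choose a sufficiently small $\kappa>0$, and set (rounding to integers where needed)
\[
\ell:=\ve^{-1}g^{-\kappa},\qquad \ell':=\ve^{-1}g^{-2\kappa},\qquad \sqrt T:=\ve^{-1}g^{-3\kappa},\qquad M:=\ve^{-1}g^{-4\kappa}.
\]
Constants $c,C$ do not depend on $\ve$, $g$, $L$ or $v$. We write $x\lesssim y$ if $x\le Cg^{-C'\kappa}y$, where $C'$ is also independent of $\kappa$. Thus $\lesssim$ absorbs powers of $\log(1/g)$, and is beaten by any fixed power of $g$ once $\kappa$ is small. An event has \emph{overwhelming probability} if it fails with probability $O(g^n)$ for every $n$.

Let $\omega_t:=(1+t)^{-1/2}$. We use the standard bounds
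\begin{equation}\label{heat}
|\nabla^mp_t(x)|\le C_m\,\omega_t^{d+m}e^{-\omega_t|x|}
\end{equation}
for the $m$th differences of the kernel $p_t$ of $e^{t\Delta}$ on $\Z^d$.

\subsection{Reflection positivity}
Let $\theta$ be the reflection in a coordinate hyperplane through lattice points. On the torus, each term of $\cS$ lies on one side of the two mirrors. Given the variables on the mirrors, the two sides are therefore independent copies of each other. So
\begin{equation}\label{RP}
\E[\Phi\cdot(\Phi\circ\theta)]\ge0
\end{equation}
for every bounded $\Phi$ that depends on one closed side only. Every infinite volume state inherits \eqref{RP}, together with the lattice symmetries and the Gibbs property. On the torus, \eqref{RP} implies the chessboard estimate \cite{FILS,Biskup}: an event in a unit cube has probability at most the $|\Lambda|$th root of the probability that all of its reflected copies occur.

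\begin{lmm}\label{plaqlmm}
For any $\eta\in(0,1)$ and any plaquette, $|U_p-I|\le g^{1-\eta}$ with overwhelming probability.
\end{lmm}
\begin{proof}
If $|U_{xy}-I|\le g$ and $|\varphi_x-\ve v|\le g$ everywhere, then $\cS\le Cg^2|\Lambda|$. So the partition function, in the variables $(U,\varphi)$, is at least $g^{C|\Lambda|}$. If all reflected copies of the event $|U_p-I|>g^{1-\eta}$ occur, then $\sum_ps(U_p)\ge cg^{2-2\eta}|\Lambda|$. By \eqref{V1}, $\int e^{-\ve^4V(\varphi/\ve)/g^2}d\varphi\le C$. So the event has probability at most $g^{-C}\exp(-cg^{-2\eta})$, uniformly in $L$.
\end{proof}

\begin{lmm}\label{azuma}
Let $(Z_t)_{t\in\Z}$ be a stationary process whose law is invariant and reflection positive under $t\mapsto-t$. Let $\xi(z,z')=-\xi(z',z)$ with $|\xi|\le1$, and let $S_n:=\sum_{t=0}^{n-1}\xi(Z_t,Z_{t+1})$. Then $\E e^{S_n/\sqrt n}\le C\sqrt n$.
\end{lmm}
\begin{proof}
Complete the bounded functions of $(Z_t)_{t\ge0}$ to a real Hilbert space, with inner product $\E[(\Phi\circ\theta)\Phi']$. For a bounded kernel $k$, let $T_k\Phi:=k(Z_0,Z_1)\Phi(Z_1,Z_2,\dots)$. By stationarity, the adjoint of $T_k$ is given by the transposed kernel. Repeated use of the Cauchy--Schwarz inequality gives
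\[
\|T_k\Phi\|^2\le\|\Phi\|^{2-2^{1-j}}\langle\Phi,(T_k^*T_k)^{2^j}\Phi\rangle^{2^{-j}}\le \|\Phi\|^{2-2^{1-j}}\|k\|_\infty^2\|\Phi\|_\infty^{2^{1-j}}.
\]
Letting $j\to\infty$ shows that $T_k$ is well-defined, with norm at most $\|k\|_\infty$. Take $k=e^{\lambda\xi}$. The symmetric part of $T_k$ is $T_{\cosh\lambda\xi}$, and so $\|e^{nT_k}\|\le e^{n\cosh\lambda}$. Since $\langle1,T_k^m1\rangle=\E e^{\lambda S_m}\ge0$ for all $m$,
\[
\frac{n^n}{n!}\E e^{\lambda S_n}\le\langle1,e^{nT_k}1\rangle\le e^{n\cosh\lambda}.
\]
Take $\lambda=n^{-1/2}$ and use Stirling's formula.
\end{proof}

\begin{lmm}\label{arealmm}
Let $\eta\in(0,1/3)$. Under $\mu$, the holonomy around any given $n\times b$ lattice rectangle with $n,b\le g^{-1}$ is within $Cg^{1-3\eta}\sqrt{nb}$ of $I$, with overwhelming probability.
\end{lmm}
\begin{proof}
Fix $x$, $b$ and $i\ne j$. Let $u,u'$ be independent Haar elements, independent of $U$. Put
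\[
Z_t:=u\,\hol(x,\;x+te_i,\;x+te_i+be_j,\;x+be_j)\,u',
\]
where the listed points are joined by straight segments. Shifting $t$ by one amounts to translating $U$ and multiplying $u,u'$ by edge variables, which preserves their joint law. So $Z$ is stationary. It is reflection invariant and reflection positive, by \eqref{RP} applied with $u,u'$ fixed. Moreover, $|Z_t-Z_{t'}|$ is the distance from $I$ of the holonomy around the rectangle between heights $t$ and $t'$.

Suppose that $1\times b$ rectangles have holonomy within $\rho$ of $I$, with overwhelming probability. Apply Lemma \ref{azuma} to plus and minus each matrix entry of $\rho^{-1}(z'-z)1_{\{|z'-z|\le\rho\}}$. By Markov's inequality, $n\times b$ rectangles have holonomy within $C\rho\sqrt n\,g^{-\eta}$ of $I$, with overwhelming probability. Use this first with $b=1$ and Lemma \ref{plaqlmm}, and then again with $i$ and $j$ exchanged.
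\end{proof}

\subsection{A small gauge}
\begin{lmm}\label{gaugelmm}
Take any cube of side at most $\ve^{-1}g^{-\beta}$. With overwhelming probability under $\mu$, there is a gauge in which $U_{xy}=e^{A_{xy}}$ and $|A_{xy}|<\ve g^\beta$ on all edges of the cube.
\end{lmm}
\begin{proof}
Enlarge the cube to have side $2^n\le2\ve^{-1}g^{-\beta}$. Take $\eta=\beta/4$ in Lemma \ref{arealmm}, and let $\rho:=Cg^{1-3\beta/4}$. With overwhelming probability, every rectangle in the cube has holonomy within $\rho$ times its longer side of $I$. Note that $\rho2^n\le Cg^{\beta/4}$.

We choose the gauge on the grids of mesh $2^k$ for $k=n,\dots,0$ in turn. Let $a_k$ be the largest norm of the logarithm of the holonomy along an edge of the $k$th grid. A spanning tree gauge on the corners gives $a_n\le C\rho2^n$.

To pass from $k+1$ to $k$, refine the directions one at a time. When direction $j$ is refined, choose the gauge at the midpoint of each edge in that direction so that its holonomy $e^\xi$ splits as $e^{\xi/2}e^{\xi/2}$. Consider a new transverse edge, with logarithm $\zeta$, that joins the midpoints of two edges with logarithms $\xi,\xi'$. Let $\zeta_0,\zeta_1$ belong to the old parallel edges on its two sides. The holonomies of the two half rectangles show that
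\[
\zeta=\zeta_0+\tfrac12(\xi'-\xi)+O(a^2+\rho2^k),\qquad \zeta=\zeta_1-\tfrac12(\xi'-\xi)+O(a^2+\rho2^k),
\]
where $a$ is the current maximal norm. So $\zeta=\frac12(\zeta_0+\zeta_1)+O(a^2+\rho2^k)$. After all $d$ directions have been refined,
\[
a_k\le\tfrac12a_{k+1}+C(a_{k+1}^2+\rho2^k).
\]
Since $\rho2^k(n-k)^2\le C\rho2^n$ is small, induction gives $a_k\le C\rho2^k(n-k+1)$. Hence $a_0\le C\rho(n+1)<\ve g^\beta$.
\end{proof}

\subsection{The Higgs field is near a vacuum}
Let $H:=(\nabla^U)^*\nabla^U$. Expanding in random walks gives the diamagnetic inequality: the kernel of $e^{-tH}$ is bounded in operator norm by that of $e^{t\Delta}$. The same is true with Dirichlet boundary conditions.

\begin{lmm}\label{varlmm}
On a torus with $L\ge1/\ve$, we can write $\varphi=u+\psi$ on a larger probability space, so that $\E|\psi_x|^p\le C_p(\ve g^\beta)^p$ for all $p$ and the following holds. For every field $\bar\varphi$ that depends only on $U$ and satisfies $|\bar\varphi_x|\le C\ve$,
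\[
\E\Big[\|\nabla^Uu\|_2^2+\ve^4\sum_xV(\varphi_x/\ve)\Big]\le\E\Big[\|\nabla^U\bar\varphi\|_2^2+2\ve^4\sum_xV(\bar\varphi_x/\ve)\Big]+C\ve^4g^\beta|\Lambda| .
\]
\end{lmm}
\begin{proof}
Condition on $U$. Let $\Gamma$ be the centered Gaussian law with covariance $g^2(H+\ve^2)^{-1}$. Its variances are at most $Cg^2\log(2/\ve)\le C(\ve g^\beta)^2$, by the diamagnetic inequality. The conditional law $\mu_U$ of $\varphi$ is proportional to $e^{-\Phi}\Gamma$, where
\[
g^2\Phi:=\ve^4\sum_xV(\varphi_x/\ve)-\tfrac12\ve^2\|\varphi\|_2^2.
\]
So $\mu_U$ minimizes the sum of the mean of $\Phi$ and the relative entropy with respect to $\Gamma$. The translate of $\Gamma$ by $\bar\varphi$ has relative entropy $\langle\bar\varphi,(H+\ve^2)\bar\varphi\rangle/2g^2$. Talagrand's inequality \cite{Tal} gives a coupling $\varphi=u+\psi$ with $\psi\sim\Gamma$, for which $\E\langle u,(H+\ve^2)u\rangle/2g^2$ is at most the relative entropy of $\mu_U$. Therefore
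\begin{multline*}
\E\Big[\tfrac12\|\nabla^Uu\|_2^2+\tfrac12\ve^2(\|u\|_2^2-\|\varphi\|_2^2)+\ve^4\sum_xV(\varphi_x/\ve)\Big]\\
\le\tfrac12\|\nabla^U\bar\varphi\|_2^2+\ve^4\sum_x\E V((\bar\varphi_x+\psi_x)/\ve).
\end{multline*}
On the right, $\E V((\bar\varphi_x+\psi_x)/\ve)\le V(\bar\varphi_x/\ve)+Cg^\beta$. On the left, by \eqref{V1},
\[
\tfrac12\ve^2(|\varphi_x|^2-|u_x|^2)\le\ve^2|\varphi_x||\psi_x|\le\ve^4\big(\tfrac12V(\varphi_x/\ve)+C|\psi_x/\ve|+C|\psi_x/\ve|^2\big).
\]
Combine these bounds and average over $U$.
\end{proof}

Taking $\bar\varphi=0$ gives $\E V(\phi_x)\le C$ uniformly in $L$. So the torus measures are tight.

\begin{prop}\label{smallprop}
With $\mu$-probability tending to one, there are $v\in\cV$ and a gauge on the cube $[-M,M]^d$ in which $|A_{xy}|\le\ve g^{2\nu}$ and $|\varphi_x-\ve v|\le\ve g^{2\nu}$ everywhere.
\end{prop}
\begin{proof}
The event is local and closed, so it suffices to bound its probability on large tori along the sequence that defines $\mu$. The event of Lemma \ref{gaugelmm} is open, so it has probability at least $1-g$ on these tori.

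\emph{Step 1: smallness on average.} Tile the torus, up to a negligible fraction, by cubes of side $\lfloor\ve^{-1}g^{-\beta}\rfloor$. In each cube that has a gauge as in Lemma \ref{gaugelmm}, let $\bar\varphi$ be, in that gauge, a fixed element of $\ve\cV$ times a cutoff function. The cutoff is $\ve$-Lipschitz, vanishes on the boundary of the cube, and equals $1$ at distance at least $1/\ve$ from it. Elsewhere let $\bar\varphi=0$. The cutoff layers occupy a fraction $O(g^\beta)$ of the volume. So the right side in Lemma \ref{varlmm} is at most $C\ve^4g^\beta|\Lambda|$.

By averaging over positions and Markov's inequality, there is a cube $Q'$ of radius $2M$ on which, with probability $1-O(g^{\beta/2})$, the averages of
\[
\ve^{-4}|\nabla^Uu|^2,\qquad V(\varphi/\ve),\qquad \ve^{-2}|\psi|^2
\]
are all at most $g^{\beta/2}$. Use the gauge of Lemma \ref{gaugelmm} on $Q'$. The ordinary gradient satisfies $|du|\le|\nabla^Uu|+C\ve g^\beta|u|$, and $|u|^2$ has average $O(\ve^2)$ by \eqref{V1}. So Poincar\'e's inequality shows that $|\varphi-\bar u|^2$ has average $\lesssim\ve^2g^{\beta/2}$, where $\bar u$ is the average of $u$. At some site, both this quantity and $V(\varphi/\ve)$ are at most three times their bounds. By \eqref{V1}, there is $v\in\cV$ such that
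\begin{equation}\label{L2small}
\frac1{|Q'|}\sum_{x\in Q'}|\varphi_x-\ve v|^2\lesssim\ve^2g^{\beta/q}=\ve^2g^{8\nu}.
\end{equation}
By translation invariance, we may take $Q'$ to be centered at the origin.

\emph{Step 2: uniform smallness.} Keeping $U$ and the boundary values fixed, run
\[
d\varphi=-\big(H\varphi+\ve^3\nabla V(\varphi/\ve)\big)dt+\sqrt2\,g\,dW
\]
in the interior of $Q'$ until time $\ve^{-2}$, where $W$ is a standard Brownian motion. This preserves the Gibbs measure. Let $\zeta$ solve the same equation without the term in $V$, with initial and boundary values $\ve v$. If $H_0$ is $H$ with Dirichlet conditions, then
\[
\zeta_t-\ve v=-\int_0^te^{-t'H_0}(\nabla^U)^*\nabla^U(\ve v)\,dt'+\sqrt2\,g\int_0^te^{-(t-t')H_0}dW_{t'}.
\]
By the diamagnetic inequality, the last term is uniformly $\lesssim g$ with overwhelming probability. For the first term, the spectral theorem gives
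\[
\|\nabla^Ue^{-tH_0}\delta_x\|_2\le C\omega_t\|e^{-tH_0/2}\delta_x\|_2\le C\omega_t^{1+d/2}.
\]
Apply the Cauchy--Schwarz inequality within distance $g^{-\kappa}/\omega_t$ of $x$, and the diamagnetic inequality outside. This gives $\|\nabla^Ue^{-tH_0}\delta_x\|_1\lesssim\omega_t$. Since $|\nabla^U(\ve v)|\le C\ve^2g^\beta$, we conclude that $|\zeta_t-\ve v|\lesssim\ve g^\beta$ uniformly.

Let $z:=\varphi-\zeta$. Since the $U_{xy}$ are orthogonal and \eqref{V2} holds,
\[
\partial_t|z|\le\Delta|z|+C\ve^2|z|+\ve^3|\nabla V(\zeta/\ve)|,
\]
and the last term is $\lesssim\ve^3g^\beta$. Use the maximum principle at time $\ve^{-2}$ and $x\in[-M,M]^d$. The initial values contribute at most $C\ve^d\sum_{y\in Q'}|z_0(y)|\lesssim\ve g^{4\nu}$, by \eqref{L2small}. The boundary values contribute at most $g^{-C}e^{-c\ve M}$. So $|\varphi_x-\ve v|\lesssim\ve g^{4\nu}$ at the final time. As the dynamics preserves the measure, this proves the proposition.
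\end{proof}

\section{The Langevin dynamics near a vacuum}\label{dynsec}
\subsection{The gauge fixed dynamics}
We treat two situations together. In the first, $Q=[-M,M]^d$, the final time is $T_Q=T$, and the active variables evolve by the diffusion with generator $g^2\Delta-\nabla\cS\cdot\nabla$. Here $\Delta$ is the Laplace--Beltrami operator in the active variables. This diffusion is reversible for the conditional Gibbs measure given the frozen variables, so it preserves $\mu$. In the second, $Q$ has radius $R$, the final time $T_Q$ is a fixed multiple of $\ve^{-2}$, and the evolution is the gradient flow. This case is obtained from the first by deleting the noise. In both cases $\sqrt{T_Q}$ is at most the side of $Q$, and
\begin{equation}\label{epsomega}
\ve\lesssim\omega_t\qquad\text{for }t\le 2T_Q.
\end{equation}

Fix $v\in\cV$, and use the coordinates $X=(A,\eta)$ defined by $U_{xy}=e^{A_{xy}}$ and $\varphi_x=\ve v+\eta_x$. In this section $i,j,k,l,a,b$ index the real coordinates of $X$, and $|k-l|$ is the lattice distance between their positions. Let
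\[
\cD X:=(dA,\ d\eta+\ve\sT A),\qquad \cR\lambda:=(-d\lambda,\ \ve\sT\lambda),
\]
where $\lambda$ is a $\fg$-valued function on the interior vertices of $Q$. The quadratic part of $\cS$ is $\frac12|\cD X|^2+\frac12\ve^2\langle\eta,\nabla^2V(v)\eta\rangle$, and $\cR\lambda$ is the linearized gauge transform.

Apply to the evolving configuration the gauge transform that solves $\dot\gamma=\lambda\gamma$, $\gamma_0=I$. Here $\lambda:=-\cR^*X$, and $X$ denotes the coordinates of the transformed configuration. We do this until the time $\tau$ when $\|X\|_\infty$ reaches $r$. Gauge transforms are isometries that preserve $\cS$. So $X$ is again a diffusion, whose drift is augmented by the infinitesimal gauge transform with parameter $\lambda$. Its martingale part is $\sqrt2\,g\,\Sigma(X)dW$, where $W$ is a standard Brownian motion. Because exponential coordinates are normal coordinates, $\Sigma$ is block diagonal with $\Sigma=I+O(|A|^2)$.

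The linear part of the drift is $-\HH X$, where
\[
\HH:=\cD^*\cD+\cR\cR^*+\ve^2\nabla^2V(v).
\]
If the frozen coordinates vanish, summation by parts cancels the terms that mix $A$ and $\eta$, and leaves $\HH=-\Delta+\ve^2\sM$. Here $\eta$ has Dirichlet conditions. A component of $A$ has Neumann conditions on the two faces orthogonal to its direction, and Dirichlet conditions on the others.

Let $S_t$ be the solution operator of the linear equation, in which the frozen coordinates stay constant. Let $S_t^\circ$ be its active block, extended by zero. Let $\Psi_t:=\sqrt2\,g\int_0^tS^\circ_{t-t'}dW_{t'}$, whose covariance is $C_t=2g^2\int_0^tS^\circ_{2t'}dt'$.

\subsection{Kernel estimates}
Call $(b,b')$ a \emph{pair} if $b'$ is a translate of $b$ by a unit vector, and both lie in $Q$. Let $w(j):=(1+\dist(j,\partial Q))^{-1}$. The method of images and \eqref{heat} give
\begin{equation}\label{images}
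|\nabla^mS_t^\circ(k,l)|\le C\omega_t^{d+m}e^{-\omega_t|k-l|/C}\qquad(m\le2,\ t\le2T_Q),
\end{equation}
with differences taken over pairs in either variable.

\begin{lmm}\label{kernellmm}
For $t\le T_Q$ and any pair $(b,b')$,
\begin{gather}
\sum_l|S_t(k,l)|\lesssim1,\qquad \sum_l|S_t(b,l)-S_t(b',l)|\lesssim\omega_t+w(b),\label{K1}\\
|C_t(k,l)|\lesssim g^2,\qquad |C_t(b,l)-C_t(b',l)|\lesssim g^2(1+|b-l|)^{-1},\label{K2}\\
\sum_j|S_t^\circ(k,j)|\big(w(j)+(1+|j-l|)^{-1}\big)\lesssim\omega_t.\label{K3}
\end{gather}
\end{lmm}
\begin{proof}
Integrating \eqref{images} in time gives \eqref{K2}, because $d\ge2$. For \eqref{K3}, bound both weights by sums of functions of the form $(1+|j_1-c|)^{-1}$, where $j_1$ is one spatial coordinate of $j$, and sum first over the other spatial coordinates.

In \eqref{K1}, the active $l$ are covered by \eqref{images}. For active $k$ and frozen $l$, we have $S_t(k,l)=-\int_0^t(S^\circ_{t'}\cD^*\cD)(k,l)\,dt'$, since $\cR^*$ involves only active coordinates. By \eqref{images} and \eqref{epsomega}, the sum of the absolute value of the integrand over frozen $l$ is $\lesssim\omega_{t'}^2$. After a difference in $k$, it is $\lesssim\omega_{t'}^3\exp(-\omega_{t'}\dist(k,\partial Q)/C)$. The time integrals are $\lesssim1$ and $\lesssim w(k)$. Finally, if $b$ or $b'$ is frozen, then $w(b)\ge c$ and the second bound follows from the first.
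\end{proof}

\subsection{An expansion on polynomials}
All polynomials in $X$ below have degree bounded in terms of $n_0$. Let $\|P\|$ be the sum over the monomials of $P$ of the absolute value of the coefficient times $r^{\text{degree}}$. Let
\[
[P]:=r\max_{i\text{ active}}\|\partial_iP\| .
\]
Then $\|PP'\|\le\|P\|\|P'\|$ and $r\sum_i\|\partial_iP\|\le C\|P\|$. So, when $\|X\|_\infty\le r$,
\begin{equation}\label{evalbound}
|P(X)|\le\|P\|,\qquad \sum_{i\text{ active}}|\partial_iP(X)|^2\le Cr^{-2}\|P\|\,[P].
\end{equation}
Let $\cL_0$ be the generator of the linear equation, with semigroup $E_tP(X)=\E P(S_tX+\Psi_t)$. For active $i$,
\begin{equation}\label{commute}
\partial_iE_tP=\sum_kS^\circ_t(k,i)\,E_t\partial_kP .
\end{equation}
Wick's formula, Lemma \ref{kernellmm} and $g\le r$ give the first of the following bounds, and \eqref{commute} and \eqref{images} give the other two:
\begin{equation}\label{Ebounds}
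\|E_tP\|\lesssim\|P\|,\qquad[E_tP]\lesssim[P],\qquad[E_tP]\lesssim\omega_t^d\|P\|.
\end{equation}

Expand the coefficients of the generator of $X$ to degree $n_0$, and call the result $\cL_0+\cL_1$. On $\{\|X\|_\infty\le r\}$, the coefficients of the remainder are $O((r/\ve)^{n_0})$.

\begin{lmm}\label{structlmm}
We have $\cL_1=\sum_{j\text{ \rm active}}N_j\partial_j+\cL^\flat$, where
\[
\|\cL^\flat P\|\le C\ve r\|P\|,\qquad[\cL^\flat P]\le C\ve r[P].
\]
Each $N_j$ is a bounded linear combination of boundedly many terms $X_a(X_b-X_{b'})$, where $(b,b')$ is a pair and $a,b$ are within bounded distance of $j$. Moreover, $\E N_j(\Psi_t)=0$.
\end{lmm}
\begin{proof}
Let $N_j$ be the quadratic part of the drift, with the contribution of $V$ removed and $\ve$ set to $0$. The other terms of $\cL_1$ are local, and are of four kinds.
\begin{itemize}
\item Quadratic drift terms with a factor $\ve$, and drift terms of degree at least three. Their coefficients have norm $O(\ve r^2)$.
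\item The nonlinear part of $\ve^3\nabla V(v+\eta/\ve)$, whose norm is also $O(\ve r^2)$.
\item Second order terms with coefficients $g^2O(|A|^2)$.
\item First order terms with coefficients $g^2O(|A|)$.
\end{itemize}
Since $g^2\le\ve r$, the bounds on $\cL^\flat$ follow.

At $\ve=0$, the cubic part of $\cS$ is a sum of terms $\langle dA_p,[A_e,A_{e'}]\rangle$ with $e,e'\in p$, and terms $\langle d\eta_{xy},A_{xy}\eta_y\rangle$. Differentiating either keeps the factor $dA$ or $d\eta$, or produces a difference of two translates of a product. The discrete Leibniz rule puts the latter in the stated form. The gauge fixing drift contributes $[A_e,d^*A_x]$ and $(d^*A_x)\eta_x$, which have this form too.

Thus $N_j$ is made of brackets $[A_e,A_{e'}]$, products of $A$ with $\eta$, and terms $\langle\eta_x,\xi\eta_y\rangle$ with $\xi\in\fg$ acting antisymmetrically. The $A$ and $\eta$ parts of $\Psi_t$ are independent. The covariance between any two edges or any two vertices is a function of $\sM$, and hence a symmetric matrix. So all these terms have mean zero.
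\end{proof}

The next lemma is the key estimate. Each nonlinear term gains a factor $\omega$ from one of the two adjacent time intervals.

\begin{lmm}\label{vertexlmm}
For $t,t'\le T_Q$,
\[
\|E_t\cL_1E_{t'}P\|\lesssim r(\omega_t+\omega_{t'})\|P\|,\qquad[E_t\cL_1E_{t'}P]\lesssim r(\omega_t+\omega_{t'})[P].
\]
\end{lmm}
\begin{proof}
By \eqref{epsomega} and \eqref{Ebounds}, we may replace $\cL_1$ by $\cL^\sharp:=\sum_jN_j\partial_j$. Gaussian integration by parts gives, for any polynomial $P'$,
\[
E_t[(X_b-X_{b'})P']=\big((S_tX)_b-(S_tX)_{b'}\big)E_tP'+\sum_l\big(C_t(b,l)-C_t(b',l)\big)E_t\partial_lP' .
\]
Take $P'=E_{t'}P$. By \eqref{commute} and \eqref{K3}, $\sum_l(1+|b-l|)^{-1}\|\partial_lP'\|\lesssim\omega_{t'}\|P\|/r$, the sum being over active $l$. So \eqref{K1} and \eqref{K2} give
\begin{equation}\label{Va}
\|E_t[(X_b-X_{b'})E_{t'}P]\|\lesssim r(\omega_t+\omega_{t'}+w(b))\|P\|.
\end{equation}
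Next take $P'=X_aE_{t'}P$, and sum over the terms of $N_j$. The terms in which $\partial_l$ falls on $X_a$ add up to $\E N_j(\Psi_t)\cdot E_{t+t'}P=0$. The rest are bounded as before, so
\begin{equation}\label{Vb}
\|E_t[N_jE_{t'}P]\|\lesssim r^2(\omega_t+\omega_{t'}+w(j))\|P\|.
\end{equation}
Since $E_t\cL^\sharp E_{t'}P=\sum_{j,k}S^\circ_{t'}(k,j)E_t[N_jE_{t'}\partial_kP]$, the first claim follows from \eqref{Vb} and \eqref{K3}.

For the second claim, let $P_j:=\sum_kS^\circ_{t'}(k,j)\partial_kP$, so that $\|P_j\|\lesssim[P]/r$. For active $i$,
\[
\partial_iE_t\cL^\sharp E_{t'}P=\sum_lS_t^\circ(l,i)\,E_t\cL^\sharp E_{t'}P_l+\sum_{j,l}S^\circ_t(l,i)\,E_t[(\partial_lN_j)E_{t'}P_j].
\]
The first sum has norm $\lesssim(\omega_t+\omega_{t'})[P]$, by the first claim. In the second sum, a term $X_a(X_b-X_{b'})$ of $N_j$ produces
\[
S^\circ_t(a,i)(X_b-X_{b'})+\big(S^\circ_t(b,i)-S^\circ_t(b',i)\big)X_a .
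\]
Sum over $j$, using \eqref{Va} and \eqref{K3} for the first part and \eqref{images} for the second. The result again has norm $\lesssim(\omega_t+\omega_{t'})[P]$.
\end{proof}

Define the Dyson series
\[
\Theta_t^{(n)}:=\int_{t_0+\dots+t_n=t}E_{t_n}\cL_1E_{t_{n-1}}\cdots\cL_1E_{t_0}\,dt_1\cdots dt_n,\qquad\Theta_t:=\sum_{n=0}^{n_0}\Theta_t^{(n)},
\]
where $\Theta_t^{(0)}=E_t$.

\begin{lmm}\label{dysonlmm}
Let $p\in\{0,1\}$, $n\le n_0$ and $t\le T_Q$. If $\|E_{t'}P\|\lesssim\rho\,\omega_{t'}^p$ for all $t'\le t$, then
\[
\|\Theta_t^{(n)}P\|\lesssim\rho\,\omega_t^p(r/\ve)^n,\qquad[\Theta_t^{(n)}P]\lesssim\rho\,\omega_t^{p+d}(r/\ve)^n .
\]
If $[E_{t'}P]\lesssim\rho'\omega_{t'}^p$ for all $t'\le t$, then $[\Theta_t^{(n)}P]\lesssim\rho'\omega_t^p(r/\ve)^n$.
\end{lmm}
\begin{proof}
Split each $E_{t_m}$ into three equal factors. Use the outer ones in Lemma \ref{vertexlmm}, or in the hypothesis on $P$, and bound the middle ones by \eqref{Ebounds}. The norm of the integrand is then
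\[
\lesssim\rho\,r^n\omega_{t_0}^p\prod_{m=1}^n(\omega_{t_m}+\omega_{t_{m-1}}).
\]
On expanding, we get products $\prod_m\omega_{t_m}^{e_m}$ with $e_m\le2$ and $\sum_me_m=n+p$. The longest $t_m$ is at least $t/(n+1)$, so its factor is at most $C\omega_t^{e_m}$. Each of the other $n$ variables integrates to $\lesssim\omega_t^{e_m-2}$. The total is $\lesssim\rho\,r^n\omega_t^{p-n}$, and $\omega_t^{-1}\lesssim\ve^{-1}$. This proves the first bound, and the third is proved in the same way. For the second, apply the last bound of \eqref{Ebounds} to the middle factor of the longest interval, and use $[\,\cdot\,]$ from there on.
\end{proof}

The operators $E_t$, $\cL_1$ and $\Theta_t$ also make sense on all of $\Z^d$, where they act on polynomials with summable coefficients and commute with translations. We mark these versions by a superscript $\infty$. All the estimates above hold for them, with $w=0$.

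\begin{lmm}\label{locallmm}
Suppose that $\|P\|\le1$, that $P$ involves only coordinates at distance at least $\rho$ from $\partial Q$, and that $\rho\,\omega_{T_Q}\ge c\log^2(1/g)$. Then $\|\Theta_tP-\Theta_t^\infty P\|=O(g^n)$ for every $n$, uniformly in $t\le T_Q$.
\end{lmm}
\begin{proof}
Expand both sides by Wick's formula. In each term, every coordinate that occurs is joined to a coordinate of $P$ by a chain of at most $n_0+1$ kernels $S$ and $n_0$ local operators. If some chain travels a distance $\rho/2$, the exponential decay of the kernels gives a factor $\exp(-c\rho\,\omega_{T_Q})$. Otherwise the local operators agree, and $S$ and $C$ differ from their versions on $\Z^d$ by boundary terms that carry the same factor. The remaining sums and integrals are at most $g^{-C}$.
\end{proof}

\subsection{The field stays small}
Since $\partial_t\Theta_t=(\cL_0+\cL_1)\Theta_t-\cL_1\Theta_t^{(n_0)}$, It\^o's formula for $t'\mapsto\Theta_{t-t'}P(X_{t'})$ gives the following. If $\|P\|\le1$ and $t\le T_Q$, then on the event $\{\tau\ge t\}$,
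\begin{equation}\label{ito}
P(X_t)=\Theta_tP(X_0)+\sqrt2\,g\int_0^t\big\langle\nabla\Theta_{t-t'}P(X_{t'}),\Sigma(X_{t'})\,dW_{t'}\big\rangle+O(g^{d+2}).
\end{equation}
Indeed, by Lemma \ref{dysonlmm}, the term $\cL_1\Theta^{(n_0)}P$ and the Taylor remainder of the generator contribute $\lesssim T_Q\,r^{-2}(r/\ve)^{n_0}\lesssim g^{\nu n_0-4}$.

\begin{lmm}\label{staylmm}
If $\|X_0\|_\infty\lesssim\ve g^{2\nu}$, then with overwhelming probability, $\tau>T_Q$ and $\|X_t\|_\infty\lesssim\ve g^{2\nu}$ for all $t\le T_Q$. For the gradient flow, this holds deterministically.
\end{lmm}
\begin{proof}
Apply \eqref{ito} with $P=X_k$. By \eqref{K1} and Lemma \ref{dysonlmm},
\[
|\Theta_tP(X_0)|\lesssim\|X_0\|_\infty+r^2/\ve\lesssim\ve g^{2\nu}.
\]
By \eqref{evalbound} and Lemma \ref{dysonlmm}, the martingale stopped at $\tau$ has quadratic variation $\lesssim g^2\int_0^{T_Q}\omega_t^d\,dt\lesssim g^2$. So it is $\lesssim g$ with overwhelming probability. Take a union bound over $k$ and over the times $t\in g\Z$. Between two consecutive such times and before $\tau$, each coordinate moves by $\lesssim g$ with overwhelming probability, since the drift is $O(r)$. So $\|X_t\|_\infty\lesssim\ve g^{2\nu}$ up to time $\min\{\tau,T_Q\}$. For small $\kappa$ this is less than $r/2$, which forces $\tau>T_Q$.
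\end{proof}

\section{Proofs of the main results}
Start the Langevin dynamics in $[-M,M]^d$ from a sample of $\mu$. On the event of Proposition \ref{smallprop}, choose a vacuum $v$ and an initial gauge measurably, and construct $X_t$ as in Section \ref{dynsec}. With probability tending to one, $X_T$ is defined, $\|X_T\|_\infty\lesssim\ve g^{2\nu}$, and $X_T$ is a gauge transform of a configuration with law $\mu$. We evaluate all observables on $X_T$. Extend $X_0$ by zero to $\Z^d$. Extend $W$ to $\Z^d$ by independent Brownian motions, and let $\Psi_T^\infty$ be the corresponding Gaussian field.

\subsection{Gaussian approximation with a background}
Call a polynomial $P=P^\lin+P'$ \emph{admissible} if $P^\lin$ is linear and, for all $t\le T$,
\[
\|P^\lin\|\lesssim r\ve,\quad[P^\lin]\lesssim r\ve^{d+1},\quad\|E^\infty_tP'\|\lesssim r^2\ve^{-1}\omega_t,\quad[E^\infty_tP']\lesssim r^2\ve^{d-1}\omega_t .
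\]
Vector valued polynomials are treated componentwise.

\begin{lmm}\label{decomplmm}
If $P$ is admissible, $\|P\|\le1$, and $P$ involves only coordinates in $[-M/2,M/2]^d$, then with overwhelming conditional probability given $X_0$,
\[
P(X_T)=\Theta^\infty_TP(X_0)+P^\lin(\Psi_T^\infty)+O(\sigma g^{\nu/2}).
\]
\end{lmm}
\begin{proof}
Use \eqref{ito}, and replace $\Theta$ by $\Theta^\infty$ using Lemma \ref{locallmm}. Let $P_t:=\Theta^\infty_tP-E^\infty_tP^\lin$. Apply Lemma \ref{dysonlmm} with $p=0$ and $n\ge1$ to $P^\lin$, and with $p=1$ to $P'$. Together with \eqref{epsomega}, this gives
\[
\|P_t\|\lesssim r^2\ve^{-1}\omega_t,\qquad[P_t]\lesssim r^2\ve^{d-1}\omega_t.
\]
By \eqref{evalbound}, the part of the martingale that comes from $P_t$ has quadratic variation
\[
\lesssim g^2r^2\ve^{d-2}\int_0^T\omega_t^2\,dt\lesssim\sigma^2g^{2\nu}.
\]
The part that comes from $E_t^\infty P^\lin$ and $\Sigma-I$ has quadratic variation $\lesssim g^2r^4\ve^{d+2}T\lesssim\sigma^2r^4$. What remains is $P^\lin(\Psi^\infty_T)$, apart from the noise at inactive coordinates. In the applications $P^\lin$ is supported in $[-M/2,M/2]^d$ up to terms of norm $O(g^n)$; in general, apply Lemma \ref{locallmm} to $P$ to see that this noise contributes an error of the same order as the ones already bounded.
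\end{proof}

Let $O_x$ denote either $O^t(x)$, which we call \emph{type (a)}, or $\langle h(\phi_x),O(x)\rangle$, which we call \emph{type (b)}. Let $O^\lin(x)$ be the linear part of $O(x)$ in $X$. It is a local average of components of $\cD X$. Call a function $f$ on $\Z^d$ a \emph{weight} if it is supported in $[-3\ell',3\ell']^d$ and
\[
\|f\|_1\le C,\qquad\|f\|_\infty\le C\ve^d,\qquad\|\nabla f\|_1\le C\ve,\qquad\|\nabla f\|_\infty\le C\ve^{d+1}.
\]

\begin{lmm}\label{obslmm}
There is a polynomial $P_0$ in the coordinates within distance $R$ of the origin, whose translates $P_x$ have the following properties. If $\|X\|_\infty\lesssim\ve g^{2\nu}$, then
\[
O_x=\gamma_xP_x(X)+O(g^{d+2}),\qquad|\gamma_x-I|\lesssim g^\nu,
\]
with $\gamma_x=I$ for type (b). For type (a), $P_x$ is admissible with linear part $P_x^\lin=O^\lin(x)\circ S^\infty_{t\ve^{-2}}$. For type (b), let $P_x^\lin=\langle h(v),O^\lin(x)\rangle$. For both types and every weight $f$, $\sum_xf(x)P_x$ is admissible with linear part $\sum_xf(x)P_x^\lin$.
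\end{lmm}
\begin{proof}
The Taylor polynomial of degree $n_0$ of $O(x)$ is $O^\lin(x)+O'(x)$, where $\|O'(x)\|\le Cr^2$. Also $\|E^\infty_{t'}O^\lin(x)\|\lesssim r\omega_{t'}$, by \eqref{heat} and \eqref{epsomega}.

For type (a), run the gauge fixed gradient flow in the cube of radius $R$. Let $P_0$ be the image of $O^\lin(0)+O'(0)$ under its operator $\Theta_{t\ve^{-2}}$. Lemma \ref{staylmm} and \eqref{ito} give the formula for $O_0$, where $\gamma_0^{-1}$ is the gauge transform accumulated at the origin. Its generator $-\cR^*X$ is a linear polynomial satisfying the same bound as $O^\lin$. So by Lemmas \ref{dysonlmm} and \ref{locallmm} it is $\lesssim r\omega_{t'}$ at time $t'$, and hence $|\gamma_0-I|\lesssim r/\ve=g^\nu$. The same two lemmas give
\[
\|P_0-P_0^\lin\|\lesssim r^2,\qquad[P_0-P_0^\lin]\lesssim r^2\ve^d.
\]
With \eqref{heat} for $P_0^\lin$, and \eqref{epsomega} and \eqref{Ebounds}, this proves admissibility. Sums against weights are admissible by the triangle inequality.

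For type (b), let $h(v)+h'(\eta_x)$ be the Taylor polynomial of degree $n_0$ of $h(v+\eta_x/\ve)$, so that $\|h'\|\le Cr/\ve$. Let $P_x:=\langle h(v)+h'(\eta_x),O^\lin(x)+O'(x)\rangle$. The bounds on the linear part follow by summation by parts. The terms containing $O'$ contribute $O(r^2)$ to $\|\cdot\|$ and $O(r^2\ve^d)$ to $[\,\cdot\,]$. It remains to treat $\langle h'(\eta_x),O^\lin(x)\rangle$. The linear form $O^\lin(x)$ involves $\eta$ only through the symmetric difference $\eta_{x+e_i}-\eta_{x-e_i}$. So, under the law of $\Psi^\infty_{t'}$, it is independent of $\eta_x$, and $E^\infty_{t'}$ factorizes:
\[
E_{t'}^\infty\langle h'(\eta_x),O^\lin(x)\rangle=\langle E^\infty_{t'}h'(\eta_x),E^\infty_{t'}O^\lin(x)\rangle.
\]
This has norm $\lesssim r^2\omega_{t'}/\ve$. By \eqref{commute} and \eqref{heat}, $r$ times the norm of its derivative in a fixed coordinate, summed over $x$, obeys the same bound. Multiplying by $\|f\|_1$ and by $\|f\|_\infty$ gives the two required estimates.
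\end{proof}

Define the \emph{background}
\[
B(x):=\Theta^\infty_TP_x(X_0),\qquad B_*:=\max_{x\in[-2\ell',2\ell']^d}|B(x)|.
\]
On $\Z^d$ we have $\cD^*\cD\le\HH$. So the covariance of $\cD\Psi_T^\infty$ is at most $g^2$ times the identity, and the same is true after applying $S^\infty_{t\ve^{-2}}$ to $\Psi_T^\infty$. Therefore
\begin{equation}\label{gaussvar}
\E\Big|\sum_xf(x)P_x^\lin(\Psi_T^\infty)\Big|^2\le Cg^2\|f\|_2^2 .
\end{equation}

For type (b), set $W_{y,x}:=I$. Lemmas \ref{decomplmm} and \ref{obslmm} imply that, for a weight $f$ supported in $[-2\ell',2\ell']^d$ and any $y$ in this cube, with probability tending to one,
\begin{equation}\label{master}
\sum_xf(x)W_{y,x}O_x=\sum_xf(x)B(x)+\sum_xf(x)P_x^\lin(\Psi_T^\infty)+O\big(g^{\nu/2}(\sigma+B_*)\big).
\end{equation}
For type (b) this is immediate. For type (a), Lemma \ref{decomplmm} applies to each $P_x$ separately, and gives $|P_x(X_T)-B(x)|\lesssim\sigma$. Since $|W_{y,x}\gamma_x-I|\lesssim g^\nu$, the transport changes each term by $\lesssim g^\nu(\sigma+B_*)$. For the same reason, \eqref{master} holds for type (a) also when $f$ is a unit mass at one point.

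\subsection{The background vanishes}
\begin{lmm}\label{smoothlmm}
There is a constant $m$, depending on $\kappa$, such that on $[-2\ell',2\ell']^d$ the function $B$ is within $g^{d+2}$ of a polynomial in $x$ of degree less than $m$.
\end{lmm}
\begin{proof}
In each term of $\Theta_T^\infty P_x$, some factor $E^\infty_{t'}$ has $t'\ge T/(n_0+1)$. All the operators commute with translations, so differences in $x$ can be applied directly after this factor. Its output is a combination of products of boundedly many linear forms $(S^\infty_{t'}X)_k$. By the Leibniz rule and \eqref{heat}, each difference gains a factor of order $T^{-1/2}$. All other factors and the time integrals are at most $g^{-C}$, with $C$ independent of $m$. So
\[
|\nabla^mB|\le C_mg^{-C}T^{-m/2}.
\]
Newton's interpolation formula gives a polynomial that approximates $B$ with error at most $C_mg^{-C}(\ell'/\sqrt T)^m=C_mg^{m\kappa-C}$. Take $m$ large.
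\end{proof}

\begin{lmm}\label{backlmm}
With probability tending to one, $B_*<\sigma g^{\kappa/2}$.
\end{lmm}
\begin{proof}
Let $i$ be the direction in which $O$ is odd. Let $f^+\ge0$ be a smooth bump at scale $\ell$ with total mass one, supported where $\ell\le x_i\le3\ell$ and $|x_j|\le\ell$ for $j\ne i$. Let $f^-$ be its mirror image. Put
\[
Y^\pm(y):=\sum_xf^\pm(x-y)W_{y,x}O_x,
\]
using mirror image paths for the two signs. Since $R<\ell$, the variable $Y^+(y)$ depends only on the half space $\{x_i\ge y_i\}$, and the reflection in its boundary turns it into $-Y^-(y)$. Let $\rho:=\sigma g^{3\kappa/4}$ and $\chi(Y):=(Y/|Y|)1_{\{|Y|\ge\rho/2\}}$. Applying \eqref{RP} to each component of $\chi(Y^+(y))$, we get
\begin{equation}\label{negative}
\E\langle\chi(Y^+(y)),\chi(Y^-(y))\rangle\le0
\end{equation}
under $\mu$. The inner product is gauge invariant, so it may be computed from $X_T$.

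Now let $y$ be uniform on $[-\ell',\ell']^d\cap\Z^d$ and independent of everything else. By Lemma \ref{smoothlmm} and the equivalence of norms on polynomials of bounded degree, $B$ differs from $B(y)$ by at most $Cg^\kappa B_*+Cg^{d+2}$ on the supports of $f^\pm(\cdot-y)$. By \eqref{gaussvar}, the Gaussian term in \eqref{master} has standard deviation at most $Cg\ell^{-d/2}\le C\sigma g^\kappa$. So, with probability tending to one,
\begin{equation}\label{Yclose}
|Y^\pm(y)-B(y)|\le Cg^\kappa B_*+o(\rho).
\end{equation}

If $B_*<\sigma g^{\kappa/2}$, then \eqref{Yclose} gives $|Y^+-Y^-|=o(\rho)$. So the inner product in \eqref{negative} is nonnegative.

Suppose instead that $B_*\ge\sigma g^{\kappa/2}$. Consider polynomials of degree less than $m$ with supremum norm $1$ on $[-2,2]^d$. By compactness, the volume of the set where such a polynomial has norm at most $u$ tends to zero as $u\to0$, uniformly in the polynomial. These polynomials are also uniformly Lipschitz, so the same is true for the proportion of points of a grid whose mesh tends to zero. Hence, outside an event of probability $o(1)$, we have $|B(y)|\ge g^{\kappa/4}B_*\ge\rho$. Then \eqref{Yclose} gives $|Y^\pm-B(y)|=o(|B(y)|)$, and the inner product is at least $1/2$.

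The inner product is always at least $-1$. So \eqref{negative} gives $\frac12\P(B_*\ge\sigma g^{\kappa/2})\le o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}
By \eqref{master} and Lemma \ref{backlmm}, in the gauge of $X_T$, each observable in (a) and (b) differs by $o(1)$ in probability from $\sigma^{-1}$ times its linear part evaluated at $\Psi_T^\infty$. In the same gauge, $\phi_0=v+o(1)$.

Given the initial configuration, and hence given $v$, the field $\Psi^\infty_T$ is stationary and Gaussian. Its spectral density is
\[
g^2\big(1-e^{-2T(\hat p^2+\ve^2\sM)}\big)(\hat p^2+\ve^2\sM)^{-1},\qquad\hat p^2:=\sum_j4\sin^2(p_j/2).
\]
Substitute $p=\ve k$. Then $T\ve^2\to\infty$, $\ve^{-2}\hat p^2\to|k|^2$, and $\ve^{-1}$ times the symbol of $O^\lin$ converges to the symbol that defines $\mathsf O$. So the spectral density of the fields $g^{-1}O^\lin(\Psi_T^\infty)$ converges to that of the fields $\mathsf O$ for every $k\ne0$, uniformly in $v\in\cV$. It is uniformly bounded, as in \eqref{gaussvar}. In (a) the flow supplies a factor $e^{-ct|k|^2}$, and in (b) the test function supplies rapid decay. By dominated convergence, the conditional covariances converge to those of the right sides of (a) and (b), uniformly in $v$. The limits are continuous in $v$.

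Finally we undo the choice of gauge. A gauge transform acts on $\phi_0$ and on the observables in (a) through its value at the origin, and fixes those in (b). Since $\mu$ is gauge invariant, the joint law of these variables under $\mu$ is obtained by computing them in any gauge and then applying an independent Haar element $u\in G$. Applying $u$ to the Gaussian fields for $v$ gives the Gaussian fields for $uv$, and $h$ is equivariant. So the joint law is asymptotically that of $uv$ together with the Gaussian fields for $uv$. The law of $uv$ is $G$-invariant and carried by $\cV$. This proves all the assertions. \qed

\subsection{Proof of Proposition \ref{sharpprop}}\label{sharpsec}
Here $\ve\le g$, and the potential term in $\cS$ is $\frac14(|\varphi_x|^2-\ve^2)^2$. Restricting to $|\varphi_x|\le g$ and $|U_{xy}-I|\le g$ bounds the partition function below by $g^{C|\Lambda|}$. So the chessboard estimate gives $\P(|\varphi_x|>u)\le g^{-C}e^{-cu^4/g^2}$ for $u\ge1$. The sum in (b), before division by $\sigma$, equals
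\[
\ve^{d-1}\sum_{y=x+e_1}\tfrac12\big(f(\ve x)+f(\ve y)\big)\Im(\bar\varphi_xU_{xy}\varphi_y).
\]
Choose at least $c\ve^{-d}$ of these edges, at mutual distances at least $3$, in a region where $f\ge c$. Condition on $U$, and on $\varphi$ away from the endpoints of the chosen edges. The sum becomes a constant plus independent terms, one for each chosen edge. With probability tending to one, at least half of the chosen edges have $|\varphi|\le1$ at all neighboring sites.

For such an edge, the conditional energy of $(\varphi_x,\varphi_y)\in\R^4$ is uniformly convex, and its Hessian is bounded near its minimizer. After centering at the minimizer and dividing by $g$, the conditional density is therefore at least $c$ on the unit ball. In these variables, the corresponding term is $\ve^{d-1}g^2$ times a quadratic polynomial whose leading coefficients have norm at least $c$. So this term falls in any given interval of length $\lambda:=c\ve^{d-1}g^2$ with probability at most $1-c$.

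The Kolmogorov--Rogozin inequality \cite{Rog} says that a sum of $n$ such independent terms falls in an interval of length $\lambda'\ge\lambda$ with probability at most $C\lambda'/(\lambda\sqrt n)$. So, for any fixed $u$, the probability that the sum has absolute value at most $u\sigma$ is at most
\[
C(u\sigma/\lambda+1)\ve^{d/2}+o(1)\le C(u\ve/g+\ve^{d/2})+o(1),
\]
which tends to zero. \qed

\end{document}
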